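\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{notn}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Olog}{\Omega^{\log}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathsf{e}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calS}{\mathcal{S}}
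\newcommand{\calX}{\mathcal{X}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Imag}{Im}

\title[A limit law for Hodge numbers of moduli spaces of curves]{A limit law for the Hodge numbers of moduli spaces of curves in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how the Harer--Zagier Euler characteristic is distributed along the Hodge filtration as the genus $g$ tends to infinity. The Hodge index $p$ fluctuates on the scale $g$, and $p/2g$ has a limit law which is not Gaussian. It is a compactly supported deformation of Wigner's semicircle law, with free cumulants $B_k(1)B_k(2)/k!^2$. We prove convergence of all moments for the $S_n$-equivariant Serre characteristics of $\M_{g,n}$ and $\Mbar_{g,n}$. For sufficiently deep level structures we prove weak convergence of the Hodge numbers themselves. The main tools are a difference equation for logarithmic Chern numbers, which refines the Harer--Zagier formula, and an asymptotic enumeration of stable graphs with an automorphism.
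\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The cohomology of the moduli space of curves grows factorially with the genus. Throughout, put $N=3g-3+n$ and $M=2g-2+n$. Harer and Zagier \cite{HZ} proved that the orbifold Euler characteristic of $\M_{g,n}$ is $(-1)^N\chi_{g,n}$, where
\begin{equation}\label{eq:HZ}
\chi_{g,n}=(M-1)!\,b_g,\qquad \sum_{g\ge0}b_gs^{2g}=\frac{(s/2)^2}{\sin^2(s/2)},\qquad b_g\sim\frac{4g}{(2\pi)^{2g}}.
\end{equation}

The Euler characteristic is the crudest specialization of the Serre characteristic, the class of $\sum(-1)^iH^i_c$ in the Grothendieck ring of mixed Hodge structures. The graph sums of Getzler--Kapranov \cite{GK} and Kannan--Song \cite{KS} reduce the Serre characteristics of many moduli spaces to those of the spaces $\M_{g,n}$. This geometric input is known only in low genus, or in a few fixed weights. In this paper we ask which Hodge types account for the number $\chi_{g,n}$ when $g$ is large.

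\subsection{Results and applications}
The answer is expressed through a single power series.

\begin{notn}
Let $B_k(x)$ be the Bernoulli polynomials, and set
\[
\phi_k:=\frac{B_k(1)B_k(2)}{k!^2},\qquad
\Phi(x):=\sum_{k\ge0}\phi_kx^{k-1}=\frac1x+\frac34+\frac{13}{144}x-\frac{119}{518400}x^3+\cdots.
\]
Let $\mu$ be the probability measure on $\R$ whose Cauchy transform $\int(z-\xi)^{-1}d\mu(\xi)$ is the inverse function of $\Phi$. Equivalently, the free cumulants \cite{Voi} of $\mu$ are the numbers $\phi_k$.
\end{notn}

We construct $\mu$ in Proposition \ref{prop:mu}. It has mean $3/4$ and variance $13/144$. Its support is the interval $|\xi-3/4|\le\xi_0$, where $\xi_0\approx0.592$, and its density vanishes like a square root at both ends. Truncating $\Phi$ after the linear term would give a semicircle law.

\subsubsection{The Serre characteristics of $\M_{g,n}$ and $\Mbar_{g,n}$}
For $X=\M_{g,n}$ or $\Mbar_{g,n}$ and a permutation $\rho\in S_n$, define
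\[
\e^p_\rho(X):=\sum_i(-1)^i\tr\big(\rho\mid\gr_F^pH^i_c(X;\C)\big),\qquad \e^p(X):=\e^p_{\mathrm{id}}(X).
\]
These are invariants of the coarse moduli space, and $\e^p(\Mbar_{g,n})=\sum_q(-1)^{p+q}h^{p,q}(\Mbar_{g,n})$.

\begin{mainthm}\label{thm:A}
Fix $n\ge0$ and a polynomial $f$. Then
\begin{align*}
\lim_{g\to\infty}\frac{(-1)^N}{\chi_{g,n}}\sum_pf\Big(\frac p{2g}\Big)\,\e^p(\M_{g,n})&=\int f\,d\mu,\\
\lim_{g\to\infty}\frac{(-1)^N}{\chi_{g,n}}\sum_pf\Big(\frac p{2g}\Big)\,\e^p(\Mbar_{g,n})&=e^{-2\pi^2}\int f\,d\mu.
\end{align*}
If $\e^p$ is replaced by $\e^p_\rho$ with $\rho\ne\mathrm{id}$, both limits are zero.
\end{mainthm}

So every $S_n$-isotypic component obeys the same law. Taking $f$ of degree at most two gives
\[
\sum_{p,q}(-1)^{p+q}\Big(p-\frac N2\Big)^2h^{p,q}(\Mbar_{g,n})\sim\frac{13}{36}\,g^2\sum_{p,q}(-1)^{p+q}h^{p,q}(\Mbar_{g,n}).
\]
The variance is quadratic in the dimension. For a product of curves it is linear, and the same is true for $\Mbar_{g,n}$ with $g$ fixed and $n\to\infty$, where the limit is Gaussian \cite{CK}.

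\subsubsection{Hodge numbers with level structure}
On finite covers we can remove both the signs and the restriction to polynomials. Let $\Gamma$ be a normal subgroup of finite index in the pure mapping class group $\Mod_{g,n}$. Write $\M_\Gamma$ for the quotient of Teichm\"uller space by $\Gamma$, and $\Mbar_\Gamma$ for its compactification by normalizing $\Mbar_{g,n}$. A \emph{tower} is a decreasing sequence of such subgroups $\Gamma_k$ which eventually enters every subgroup of finite index. Let $\Olog$ be the logarithmic cotangent bundle of $\Mbar_{g,n}$, with Chern roots $x_1,\dots,x_N$. Define rational numbers $\mathsf h^p_{g,n}$ by
\begin{equation}\label{eq:L2}
\sum_{p=0}^N\mathsf h^p_{g,n}\,e^{tp}=\int_{\Mbar_{g,n}}\prod_{j=1}^Nx_j\,\frac{e^{x_j+t}-1}{e^{x_j}-1}.
\end{equation}

\begin{mainthm}\label{thm:B}
\begin{enumerate}
\item For $g\ge2$ and every tower,
\[
\lim_{k\to\infty}\frac{h^{p,q}(\Mbar_{\Gamma_k})}{[\Mod_{g,n}:\Gamma_k]}=
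\begin{cases}\mathsf h^p_{g,n}&\text{if }p+q=N,\\0&\text{otherwise.}\end{cases}
\]
In particular $\mathsf h^p_{g,n}\ge0$, and $\sum_p\mathsf h^p_{g,n}=\chi_{g,n}$.
\item Fix $n$. For every interval $I\subset\R$,
\[
\lim_{g\to\infty}\ \lim_{k\to\infty}\ \frac{\sum_{p/2g\in I}\sum_qh^{p,q}(\Mbar_{\Gamma_k})}{\dim H^*(\Mbar_{\Gamma_k};\QQ)}=\mu(I).
\]
\end{enumerate}
\end{mainthm}

In this limit a typical cohomology class has $|p-q|$ of order $g$, and the proportion of Hodge classes tends to zero. The bulk of the cohomology fills the range $|p-q|\le4\xi_0g\approx2.37g$ of the middle row of the Hodge diamond. It does not reach the ends of that row, which lie at $|p-q|\approx 3g$.

\subsubsection{A refinement of the Harer--Zagier formula}
Both theorems rest on the calculation of the polynomials
\[
P_{g,n}(z_1,\dots,z_n):=\int_{\Mbar_{g,n}}\frac{c(\Olog)}{\prod_i(1-z_i\psi_i)},
\]
whose constant term is $\chi_{g,n}$ by the Gauss--Bonnet formula. Collect their coefficients in the series
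\[
\calG:=\sum_{2g-2+n>0}\frac{\hbar^{2g-2}}{n!}\sum_{\ba}\big([z^\ba]P_{g,n}\big)\,t_{a_1}\cdots t_{a_n}.
\]
Write $\partial_k=\partial/\partial t_k$ and $\calS=\sum_{k\ge0}t_{k+1}\partial_k$. For $\ba=(a_1,\dots,a_n)$, put $|\ba|=\sum a_i$ and $\ba!=\prod a_i!$.

\begin{mainthm}\label{thm:C}
\begin{enumerate}
\item The series $\calG$ satisfies
\[
4\sin^2\!\Big(\frac{\hbar\,\partial_0}2\Big)\,\calG=-\log\big(1-t_0-\hbar^2\calS\,\partial_0\calG\big).
\]
\item For $g\ge1$,
\[
P_{g,1}(z)=(z+1)(z+2)\cdots(z+2g-2)\,[s^{2g}]\Big(\frac{s/2}{\sin(s/2)}\Big)^{2-z}\exp\Big(z-\frac{zs}2\cot\frac s2\Big).
\]
\item For fixed $n$ and $\ba$, as $g\to\infty$,
\[
[z^\ba]P_{g,n}\sim\chi_{g,n}\,\frac{(2g)^{|\ba|}}{(|\ba|+1)!\;\ba!}.
\]
\end{enumerate}
\end{mainthm}

\begin{rem}
Theorem \ref{thm:A} concerns alternating sums and polynomial test functions. It does not determine any single Hodge number of $\Mbar_{g,n}$. Theorem \ref{thm:B} concerns actual Hodge numbers, but the level tends to infinity before the genus does.
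\end{rem}

\subsection{Techniques}
By Riemann--Roch, the $k$th moment of the Hodge filtration is an integral of a total Chern class against at most $k$ Chern characters. This is the mechanism behind the formulas of Libgober and Wood \cite{LW}. We expand the integral as a sum over stable graphs with an automorphism, in the spirit of \cite{KS}. Only graphs with one vertex and the trivial automorphism survive in large genus, and their loops produce the factor $e^{-2\pi^2}$. At the remaining vertex, Theorem \ref{thm:C} evaluates the integral. The factorial $(|\ba|+1)!$ in that theorem turns the result into the Lagrange inversion formula for $\Phi$, which is how free cumulants enter.

\subsection{Related work}
\subsubsection{Serre characteristics} Bini and Harer \cite{BH} computed the Euler characteristic of $\Mbar_{g,n}$, and Gorsky \cite{Gor} computed the $S_n$-equivariant Euler characteristic of $\M_{g,n}$. The current range of exact Serre characteristics is described by Bergstr\"om, Canning, Petersen and Schmitt \cite{BCPS}. In large genus, Canning, Larson, Payne and Willwacher \cite{CLPW} study Euler characteristics in the fixed weights $11$ and $13$. Kannan and Song \cite[\S1.5]{KS} propose comparing graph contributions asymptotically. Proposition \ref{prop:graphs} makes such a comparison in large genus. The dominance of irreducible curves is familiar from the theory of Weil--Petersson volumes \cite{MiZ}.

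\subsubsection{Limit laws} The closest results are those of Choi and Kiem \cite{CK}; see also Cotti \cite{Cot}. For fixed $g$ and $n\to\infty$, they show that the Betti numbers of $\Mbar_{g,n}$ are asymptotically Gaussian, and that almost all classes have type $(p,p)$. There the leading term comes from curves with only rational components, and the Hodge theory of $\M_{g,n}$ in high genus plays no role. We do not know of an earlier limit law for Hodge types as $g\to\infty$.

\subsubsection{Hurwitz numbers and $L^2$-invariants} Giacchetto, Lewa\'nski and Norbury \cite{GLN} wrote $\chi_{g,n}$ as a sum of linear Hodge integrals. They evaluated it with a formula that Dubrovin, Yang and Zagier \cite{DYZ} obtained from Hurwitz numbers. Theorem \ref{thm:C} extends this approach to arbitrary $\psi$-classes, using the Toda equation of Pandharipande \cite{Pan} and Okounkov \cite{Oko}. Part (1) of Theorem \ref{thm:B} follows from theorems of Gromov, McMullen and L\"uck by a Riemann--Roch argument. The new content of that theorem is part (2).

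\subsection{Future directions}
We expect a local limit theorem, in which $\e^p(\Mbar_{g,n})$ is asymptotically proportional to the density of $\mu$ at $p/2g$. This would require control of the $\chi_y$-genus on the whole circle $|y|=1$, whereas we work at the point $y=-1$. It would also be interesting to follow the transition to the Gaussian law of \cite{CK} as $n$ grows with $g$.

\subsection{Outline of the paper}
We construct $\mu$ in \S\ref{sec:mu} and prove Theorem \ref{thm:C} in \S\ref{sec:chern}. In \S\ref{sec:strata} we write the moments as sums over strata. In \S\ref{sec:graphs} we estimate these sums and prove Theorem \ref{thm:A}. Theorem \ref{thm:B} is proved in \S\ref{sec:level}.

\section{The limit measure}\label{sec:mu}

\begin{prop}\label{prop:mu}
There is a probability measure $\mu$ whose Cauchy transform is inverse to $\Phi$. It is symmetric about $3/4$, with support $[3/4-\xi_0,3/4+\xi_0]$, where $\xi_0=\min_{0<x\le4}(\Phi(x)-3/4)$. Its density is continuous, is positive in the interior, and vanishes like a square root at the ends. Its moments are
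\begin{equation}\label{eq:moments}
\mu_k:=\int\xi^kd\mu(\xi)=\frac1{k+1}\Res_{x=0}\Phi(x)^{k+1}dx.
\end{equation}
\end{prop}

\begin{proof}
The function $F=\Phi-3/4$ is odd. For even $k\ge4$ we have $|B_k|/k!\le2.2\,(2\pi)^{-k}$ and $B_k(2)=B_k+k$. It follows that
\[
\sum_{k\ge4}(k-1)^2|\phi_k|\,4^{k-2}<0.04.
\]
Indeed, the terms $k=4$ and $k=6$ are less than $0.0331$ and $0.0018$, and the others sum to less than $0.001$. Consider
\[
H(R,\theta):=\frac{\Imag F(Re^{i\theta})}{\sin\theta}=-\frac1R+\frac{13}{144}R+\sum_{k\ge4}\phi_kR^{k-1}\frac{\sin(k-1)\theta}{\sin\theta}.
\]
The estimate gives $\partial_RH>0$ for $0<R\le4$, and $H(4,\theta)>-\frac14+\frac{13}{36}-\frac43\cdot0.04>0$. So $H=0$ defines a real analytic Jordan curve $\gamma$ around the origin. The function $F$ is real on $\gamma$. Inside $\gamma$, the imaginary parts of $F(x)$ and $x$ have opposite signs.

The only pole of $F$ inside $\gamma$ is the simple pole at $0$. By the argument principle, $F$ maps the interior of $\gamma$ conformally onto the complement of the interval $F(\gamma)$ in the Riemann sphere. The inverse map sends the upper half-plane into the lower one and is asymptotic to $1/z$ at infinity. It is therefore the Cauchy transform of a probability measure on $F(\gamma)$. Let $\mu$ be the translate of this measure by $3/4$.

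For $x$ on the upper half of $\gamma$, the density of $\mu$ at $\Phi(x)$ is $\Imag(x)/\pi$. Let $x_0$ be the point where $\gamma$ meets the positive axis. Since $H(R,0)=RF'(R)$, we have $F'(x_0)=0$ and $F''(x_0)>0$. This gives the endpoints $3/4\pm F(x_0)$ and the square root behaviour. Numerically, $x_0\approx3.49$. Finally, substituting $z=\Phi(x)$ in Cauchy's formula gives $\mu_k=-\Res x\,\Phi^k\,d\Phi$, which is \eqref{eq:moments}.
\end{proof}

\section{Logarithmic Chern numbers}\label{sec:chern}
We write $d=z_1+\dots+z_n$, and $(x)_j=x(x+1)\cdots(x+j-1)$. For a set of indices $I$ we put $d_I=\sum_{i\in I}z_i$. The forgetful map $\pi\colon\Mbar_{g,n+1}\to\Mbar_{g,n}$ is log smooth, so
\begin{equation}\label{eq:forget}
c(\Olog_{g,n+1})=(1+\psi_{n+1})\,\pi^*c(\Olog_{g,n}).
\end{equation}
The string and dilaton equations then give
\begin{equation}\label{eq:stringdil}
P_{g,n+1}(z,0)=(M+d)\,P_{g,n}(z).
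\end{equation}

\subsection{The difference equation}

\begin{proof}[Proof of Theorem \ref{thm:C}(1)]
Let $\Lambda=\sum(-1)^i\lambda_i$ and $\calH_{g,n}(z)=\int\Lambda/\prod(1-z_i\psi_i)$, with the usual conventions $\calH_{0,1}=z_1^{-2}$ and $\calH_{0,2}=d^{-1}$. By the ELSV formula \cite{ELSV}, the generating series of connected Hurwitz numbers is
\[
H(q)=\sum_{g\ge0,\,n\ge1}\frac1{n!}\sum_{z\in\mathbb Z_{>0}^n}q^d\hbar^{2g-2+n+d}\,\calH_{g,n}(z)\prod_i\frac{z_i^{z_i}}{z_i!}\,p_{z_i}.
\]
Okounkov \cite[\S2.8]{Oko} proved that
\[
q\frac{\partial^2H}{\partial q\,\partial p_1}=q\exp\big(H(e^\hbar q)-2H(q)+H(e^{-\hbar}q)\big).
\]
Differentiate in $p_{z_1},\dots,p_{z_n}$ and set $p=0$. This gives
\[
(d+1)\sum_g\hbar^{2g}\calH_{g,n+1}(z,1)=\sum_\Pi\prod_{I\in\Pi}4\sinh^2\Big(\frac{\hbar d_I}2\Big)\sum_h\hbar^{2h-2}\calH_{h,|I|}(z_I),
\]
where $\Pi$ runs over the set partitions of $\{1,\dots,n\}$. By the string equation, multiplying $\calH$ by the sum of its arguments amounts to adding an argument $0$. Both sides are thus expressed through stable terms, which are polynomials in $z$, and the identity holds for all $z$.

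Define $\calF$ in the same way as $\calG$, with $\Lambda$ in place of $c(\Olog)$, and put $\mathcal D=\sum_k\partial_k$. Taking coefficients of $z^\ba$, we obtain
\begin{equation}\label{eq:todaF}
1+\hbar^2\partial_0\mathcal D\calF=\exp\Big(4\sinh^2\Big(\frac{\hbar\,\partial_0}2\Big)\calF\Big).
\end{equation}
At $\mathbf t=0$ both sides equal $1$. On the right this holds for dimension reasons. On the left it holds because $\calH_{g,1}(1)$ counts covers of degree one, and so vanishes for $g\ge1$.

In \eqref{eq:todaF}, the coefficient of each monomial in $\hbar,t_0,t_1$ is a polynomial in $t_2,t_3,\dots$, again by dimension. We may therefore replace $t_k$ by $t_k-1$ for all $k\ge2$. The resulting series $\calG^\vee$ also satisfies \eqref{eq:todaF}. By the standard conversion of $\kappa$-classes into additional marked points \cite{MZ}, the series $\calG^\vee$ generates the integrals of $\psi$-classes against
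\[
\Lambda\exp\Big(-\sum_{m\ge1}\frac{\kappa_m}m\Big)=c\big((\Olog)^\vee\big).
\]
For this equality see \cite[\S3]{GLN}; it is a consequence of Mumford's formula.

The operator $\mathcal D$ adds a marked point carrying $1/(1-\psi)$, which cancels the first factor in the dual of \eqref{eq:forget}. So the string equation gives
\[
\mathcal D\calG^\vee=\calS\calG^\vee+\frac{t_0^2}{2\hbar^2}+\text{const}.
\]
Hence $1+t_0+\hbar^2\calS\partial_0\calG^\vee=\exp(4\sinh^2(\hbar\partial_0/2)\calG^\vee)$. Dualizing multiplies a coefficient by $(-1)^{N-|\ba|}$, so $\calG^\vee(\hbar,t_k)=\calG(i\hbar,(-1)^{k+1}t_k)$. This substitution gives the stated equation.
\end{proof}

For $g\ge0$ and $n\ge1$, define the power series
\[
\hat P_{g,n}(z):=\frac{P_{g,n+2}(z,0,0)}{(1+d)_{2g+n-1}}.
\]
By \eqref{eq:stringdil}, we have $P_{g,n+j}(z,0,\dots,0)=(1+d)_{2g+n+j-3}\,\hat P_{g,n}(z)$ whenever $(g,n+j)$ is stable. Also, $\calS$ acts on generating polynomials as multiplication by $d$. Take the coefficient of $\hbar^{2h}$ in Theorem \ref{thm:C}(1) and divide by $(1+d)_{2h+n-1}$. We find
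\begin{equation}\label{eq:rec1}
\frac{4\sin^2(s/2)}{s^2}\sum_g\hat P_{g,n}s^{2g}=\sum_hU_{h,n}s^{2h},\qquad\text{that is,}\qquad\hat P_{g,n}=\sum_{h=0}^gb_{g-h}\,U_{h,n},
\end{equation}
where
\begin{equation}\label{eq:rec2}
U_{h,n}:=\frac1{(1+d)_{2h+n-1}}\sum_\Pi(|\Pi|-1)!\sum_{\sum h_I=h}\ \prod_{I\in\Pi}(d_I)_{2h_I+|I|-1}\,\hat P_{h_I,|I|}(z_I).
\end{equation}
The factors with $h_I=0$ and $|I|=1$ equal $1$; they come from the term $t_0$. Every other factor is divisible by $d_I$. So \eqref{eq:rec1} and \eqref{eq:rec2} determine $\hat P$ by induction on the degree in $z$. In degree zero they give $\hat P_{g,n}(0)=b_g$, which is \eqref{eq:HZ}.

\begin{proof}[Proof of Theorem \ref{thm:C}(2)]
For $n=1$, equation \eqref{eq:rec2} reads $(2h+z)U_{h,1}=z\hat P_{h,1}$. Put $u=\sum U_{h,1}s^{2h}$ and $b=\sum b_gs^{2g}$. Then $(s\partial_s+z)u=zbu$ and $u(0)=1$, so
\[
u=\Big(\frac{\sin(s/2)}{s/2}\Big)^z\exp\Big(z-\frac{zs}2\cot\frac s2\Big).
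\]
Now use $P_{g,1}=(1+z)_{2g-2}\,[s^{2g}]\,bu$.
\end{proof}

\begin{exmp}
In genus two, $5760\,P_{2,1}=5z^4+41z^3+112z^2+124z+48$. The coefficients of $z^4$ and $z^3$ agree with the known values $\int\psi^4=1/1152$ and $\int\psi^3(\lambda_1+\kappa_1)=1/480+29/5760$.
\end{exmp}

\subsection{Large genus}

\begin{proof}[Proof of Theorem \ref{thm:C}(3)]
The coefficient of $d^j$ in $\prod_{i\le m}(1+d/i)^{\pm1}$ is $O(\log^jm)$. Since $P_{g,n}=(1+d)_{M-1}\hat P_{g,n}$, it suffices to prove that
\begin{equation}\label{eq:claim}
(2\pi)^{2g}\,[z^\ba]\hat P_{g,n}\sim\frac{2\,(2g)^{K+1}}{(K+1)!\;\ba!},\qquad K=|\ba|.
\end{equation}
We induct on $K$, for all $n$ at once. The case $K=0$ is the estimate for $b_g$ in \eqref{eq:HZ}. Let $K\ge1$, and put $m=2h+n$.

The partition with one block contributes $d\,\hat P_{h,n}/(m-1+d)$ to $U_{h,n}$. By induction, its coefficient of $z^\ba$ is asymptotic to
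\begin{equation}\label{eq:linear}
\frac1{2h}\sum_{i:\,a_i>0}\frac{2\,(2h)^K\,a_i}{(2\pi)^{2h}K!\;\ba!}=\frac{2\,(2h)^{K-1}}{(2\pi)^{2h}(K-1)!\;\ba!}.
\end{equation}

Next consider a partition with $l\ge2$ blocks, and put $m_I=2h_I+|I|$. By induction, the coefficients of degree $K_I\le K$ in the factor indexed by $I$ are $O\big((2\pi)^{-2h_I}m_I!\,m_I^{K_I-2}\big)$. For fixed real numbers $c_i$ we have
\[
\sum_{\substack{m_1+\dots+m_l=m\\m_i\ge1}}\ \prod_im_i!\,m_i^{c_i}=O\big((m-1)!\;m^{\max c_i}\big).
\]
To see this, single out the largest part $m-j$, where $1\le j\le(1-1/l)m$, and use $\sum_jj^Cj!\,(m-j)!=O((m-1)!)$ over this range. After division by $(1+d)_{m-1}$, the partition contributes $O((2\pi)^{-2h}h^{K-2})$ to $[z^\ba]U_{h,n}$.

Thus $[z^\ba]U_{h,n}$ is asymptotic to \eqref{eq:linear}. Convolving with $b_{g-h}\sim4(g-h)(2\pi)^{2h-2g}$ gives a Riemann sum for
\[
\int_0^g4(g-h)\,\frac{2\,(2h)^{K-1}}{(K-1)!\;\ba!}\,dh=\frac{2\,(2g)^{K+1}}{(K+1)!\;\ba!}.
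\]
This proves \eqref{eq:claim}.
\end{proof}

We also need $\kappa$-classes, and a bound which is uniform in $n$.

\begin{defn}
The \emph{height} of a monomial in the classes $\psi_i$ and $\kappa_m$, $m\ge0$, is additive, with $\hgt(\psi_i)=1$ and $\hgt(\kappa_m)=m+1$. Here $\kappa_0=M$. We set
\[
\langle\alpha\rangle_{g,n}:=\frac1{\chi_{g,n}}\int_{\Mbar_{g,n}}c(\Olog)\,\alpha.
\]
\end{defn}

\begin{lem}\label{lem:kappa}
Let $\alpha=\prod_i\psi_i^{a_i}\prod_j\kappa_{m_j}$ have height $w$ and degree $K$.
\begin{enumerate}
\item For every stable pair $(g,n)$ we have $|\langle\alpha\rangle_{g,n}|\le C_wM^w$, where $C_w$ depends only on $w$.
\item For fixed $n$, as $g\to\infty$,
\[
\langle\alpha\rangle_{g,n}\sim\frac{(2g)^w}{(K+1)!\,\prod_ia_i!\,\prod_jm_j!}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that there are no $\kappa$-classes. Then (2) is Theorem \ref{thm:C}(3), and it implies (1) for $n\le w+3$. For larger $n$, remove markings that do not occur in $\alpha$, using \eqref{eq:stringdil}. This multiplies $P/\chi$ by a product of distinct factors $1+d/i$ with $i<M$. The coefficient of $d^j$ in that product is at most $M^j$, so (1) follows.

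In general we induct on $w$. A factor $\kappa_0$ is the scalar $M$. For $m\ge1$ and a monomial $\beta$, let $\tilde\beta$ be obtained from $\beta$ by the substitution $\kappa_j\mapsto\kappa_j-\psi_{n+1}^j$. Then $\psi_{n+1}\tilde\beta=\psi_{n+1}\pi^*\beta$. From \eqref{eq:forget} and $\chi_{g,n+1}=M\chi_{g,n}$ we get
\[
\langle\beta\kappa_m\rangle_{g,n}=M\langle\psi_{n+1}^m\tilde\beta\rangle_{g,n+1}-\langle\beta\kappa_{m-1}\rangle_{g,n}.
\]
If $\beta\kappa_m$ has height $w$, then $\psi_{n+1}^m\beta$ and $\beta\kappa_{m-1}$ have height $w-1$. The other monomials of $\psi_{n+1}^m\tilde\beta$ have height at most $w-2$. Both claims follow.
\end{proof}

The polynomials that will govern the moments are
\[
\Theta_k:=[t^k]\exp\Big(\sum_{m\ge0}m!\,\phi_{m+1}\,t^{m+1}\kappa_m\Big).
\]

\begin{prop}\label{prop:theta}
For fixed $n$ and $k$, we have $\langle\Theta_k\rangle_{g,n}=(2g)^k\big(\mu_k/k!+o(1)\big)$.
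\end{prop}

\begin{proof}
Put $R(x)=\Phi(x)-1/x=\sum_m\phi_{m+1}x^m$. Every monomial of $\Theta_k$ has height $k$, and one with $j$ factors has degree $K=k-j$. By Lemma \ref{lem:kappa}(2), the limit of $(2g)^{-k}\langle\Theta_k\rangle_{g,n}$ is
\[
\sum_{j+K=k}\frac{[x^K]R(x)^j}{j!\,(K+1)!}=\frac1{(k+1)!}\Res_{x=0}\Big(\frac1x+R(x)\Big)^{k+1}dx.
\]
By \eqref{eq:moments}, this is $\mu_k/k!$.
\end{proof}

\section{Moments as sums over strata}\label{sec:strata}
From now on $n$ is fixed. Constants may depend on $n$ and on the order of the moment, but not on $g$.

\subsection{The Lefschetz formula}
Let $\calX_j$ be the stack of pairs $(C,J)$, where $C\in\Mbar_{g,n}$ and $J$ is a set of $j$ nodes of $C$. It is smooth and proper, and $\calX_0=\Mbar_{g,n}$. Define
\[
Z_{j,\rho}(t):=\sum_{p,q}(-1)^{p+q}e^{tp}\tr\big(\rho\mid H^q(\calX_j,\Omega^p\otimes\det\C^J)\big).
\]
The extension by zero of the constant sheaf on $\M_{g,n}$ is resolved by the pushforwards of the local systems $\det\QQ^J$ on the $\calX_j$. Therefore
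\begin{equation}\label{eq:inclexcl}
\sum_p\e^p_\rho(\Mbar_{g,n})e^{tp}=Z_{0,\rho}(t),\qquad\sum_p\e^p_\rho(\M_{g,n})e^{tp}=\sum_j(-1)^jZ_{j,\rho}(t).
\end{equation}

Let $\calI_{j,\rho}$ be the stack of triples $(C,J,\sigma)$, where $\sigma$ is an automorphism of $C$ which preserves $J$ and induces $\rho$ on the markings. It is smooth and proper. The pullback of $\Omega_{\calX_j}$ splits into $\sigma$-eigenbundles $\Omega^\zeta$, and $\Omega^1$ is the cotangent bundle of $\calI_{j,\rho}$. The Riemann--Roch theorem of Kawasaki and To\"en \cite{Kaw,Toe} states that
\[
Z_{j,\rho}(t)=\int_{\calI_{j,\rho}}\sgn(\sigma|J)\prod_{x\in\Omega^1}\Big(-x\,\frac{e^{x+t}-1}{e^x-1}\Big)\prod_{\zeta\ne1}\ \prod_{x\in\Omega^\zeta}\frac{1-\zeta e^{x+t}}{1-\zeta e^x},
\]
where $x$ runs over Chern roots.

Put $L_1(x)=\log\frac{e^x-1}x$, and $L_\zeta(x)=\log(1-\zeta e^x)$ for $\zeta\neq1$. The factors above are $-(x+t)\exp(L_1(x+t)-L_1(x))$ and $\exp(L_\zeta(x+t)-L_\zeta(x))$. For a class $\alpha$ of degree $K$, we have $\int\alpha\prod_{x\in\Omega^1}(x+t)=t^K\int\alpha\,c(\Omega^1)$. Hence
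\begin{equation}\label{eq:lefschetz}
\begin{gathered}
Z_{j,\rho}(t)=\int_{\calI_{j,\rho}}(-1)^{\dim}\sgn(\sigma|J)\;c(\Omega^1)\exp\Xi,\\
\Xi:=\sum_\zeta\sum_{i\ge1,\,m\ge0}\frac{L_\zeta^{(i+m)}(0)}{i!}\,t^{i+m}\ch_m(\Omega^\zeta).
\end{gathered}
\end{equation}
Here $L_1^{(l)}(0)=B_l(1)/l$. If $\zeta$ has order $r$, then $|L_\zeta^{(l)}(0)|\le C_lr^l$.

\subsection{Strata}\label{subsec:strata}
A \emph{stratum} $S$ is a connected component of the locus in some $\calI_{j,\rho}$ where $C$ has a given number $E$ of nodes. Each $\sigma$-orbit of nodes either persists in all deformations of $(C,J,\sigma)$, or is smoothed by one local coordinate. So the strata are those of a normal crossings divisor.

Let $\overline S$ be the normalization of the closure of $S$, and let $c_S$ be the total Chern class of its logarithmic cotangent bundle. This class restricts to $c_{S'}$ on a deeper stratum $S'$. Put $\chi_S:=\int_{\overline S}c_S$. The Chern class of the tangent bundle is the sum of the logarithmic Chern classes of the strata, by the residue sequence; compare \cite{Alu}. Thus for every class $\gamma$,
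\begin{equation}\label{eq:csm}
\int_{\calI_{j,\rho}}(-1)^{\dim}c(\Omega^1)\,\gamma=\sum_S(-1)^{\dim S}\int_{\overline S}c_S\,\gamma.
\end{equation}

Let $C_v$ be a component of the normalization of $C$. Its \emph{special points} are the $n_v$ preimages of nodes and markings, and its \emph{size} is $2g_v-2+n_v$. The sizes add up to $M$.

\begin{defn}
Let $m_*$ be the largest size of a component fixed pointwise by $\sigma$, with $m_*=0$ if there is none. The \emph{complexity} of $S$ is
\[
\nu(S):=1+E+M-m_*.
\]
We call $S$ \emph{simple} if $C$ is irreducible and $\sigma=\mathrm{id}$.
\end{defn}

Complexity does not decrease when we pass to a deeper stratum.

Consider an orbit $o$ of $\ell$ components, and choose $C_v$ in it. Let $r$ be the order of $\sigma^\ell$ on $C_v$. Let $h$ be the genus of the quotient of $C_v$. Mark the quotient at the $u$ images of special points, and at the $u'$ other branch points. If $m=\ell(2g_v-2+n_v)$ is the total size of the orbit, the Riemann--Hurwitz formula gives
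\begin{equation}\label{eq:RH}
2h-2+u+\frac{u'}2\le\frac m{\ell r},\qquad\ell r\le42\,m.
\end{equation}
In particular the number of orbits, and all of the numbers $\ell,r,u,u'$, are $O(\nu(S))$.

After labelling all of these data, $\overline S$ has a finite cover $\tilde S$ which is a product, over the orbits $o$, of spaces of admissible cyclic covers \cite{ACV}. The maps from $\tilde S$ to $\overline S$ and to $\prod_o\Mbar_{h,u+u'}$ are finite, and \'etale over the interior. They therefore preserve logarithmic cotangent bundles. In particular $\chi_S=|\chi^{\mathrm{orb}}(S)|>0$. For a class $\beta$ on $\tilde S$, put
\[
\langle\beta\rangle_S:=\int_{\tilde S}c_S\,\beta\Big/\int_{\tilde S}c_S.
\]

A \emph{polynomial on $S$} is a polynomial in the $\kappa$- and $\psi$-classes of the factors $\Mbar_{h,u+u'}$. Its \emph{norm} $\|\beta\|$ is the sum of the absolute values of its coefficients. For a monomial, $\langle\,\cdot\,\rangle_S$ is the product of the brackets of the factors. So Lemma \ref{lem:kappa}(1) gives
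\begin{equation}\label{eq:bracket}
|\langle\beta\rangle_S|\le C_w\|\beta\|\,g^w\qquad\text{if $\beta$ has height at most }w.
\end{equation}

\subsection{Expanding the Chern characters}

\begin{lem}\label{lem:step}
Let $\alpha$ be a monomial on $S$, and let $\gamma$ be a class on $\calI_{j,\rho}$. Then
\[
\chi_S\,\langle\alpha\gamma\ch_m(\Omega^\zeta)\rangle_S=\chi_S\,\langle\alpha\gamma\beta_S\rangle_S+\sum_{S'}\chi_{S'}\langle\gamma\beta_{S'}\rangle_{S'},
\]
where $S'$ runs over the strata in the closure of $S$ with one more orbit of nodes. Moreover:
\begin{enumerate}
\item $\beta_S$ and $\beta_{S'}$ are polynomials of height at most $m+1$ and $\hgt(\alpha)+m-1$, respectively;
\item their norms are at most $C\nu(S)^C$ and $C\nu(S')^C$, where $C$ depends only on $n$, $m$ and $\hgt(\alpha)$;
\item $\Omega^\zeta$ vanishes on $S$ unless $\zeta$ has order $O(\nu(S)^2)$;
\item if $S$ is simple and $\zeta=1$, the part of $\beta_S$ of height $m+1$ is $B_{m+1}(2)\kappa_m/(m+1)!$.
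\end{enumerate}
If $\sigma=\mathrm{id}$, the same holds with $\Olog$ in place of $\Omega^1$.
\end{lem}

\begin{proof}
The residue sequences give an equality in the $\sigma$-equivariant $K$-theory of $\overline S$:
\begin{equation}\label{eq:K}
[\Omega_{\calX_j}]=\sum_v[\Olog_{g_v,n_v}]+\sum_{e\notin J}[N_e^\vee]-\sum_\delta\iota_{\delta*}[\C^{O_\delta}].
\end{equation}
Here $N_e^\vee$ is the product of the two cotangent lines at the node $e$. The last sum runs over the normalized boundary divisors $\iota_\delta\colon\delta\to\overline S$, and $O_\delta$ is the new orbit of nodes along $\delta$. We treat the three sums in turn.

The $\zeta$-eigenbundle of $\bigoplus_{v\in o}\Olog_{g_v,n_v}$ is the $\zeta^\ell$-eigenbundle of $\sigma^\ell$ on one summand. That summand is the bundle of quadratic differentials with simple poles at the special points. Push these differentials forward to the quotient curve, whose marked points we call $p_i$. Each eigenbundle then takes the form $R\pi_*\mathcal L$, where $\mathcal L$ is an $r$th root of $\omega_{\log}^{2r}(-\sum a_ip_i)$ and $0\le a_i\le2r$. Chiodo's formula \cite{Chi} gives
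\begin{multline*}
(m+1)!\,\ch_m(R\pi_*\mathcal L)=B_{m+1}(2)\,\kappa_m-\sum_iB_{m+1}\Big(\frac{a_i}r\Big)\psi_i^m\\
+\frac12\sum_{\Delta}e_\Delta\,B_{m+1}\Big(\frac{a_\Delta}r\Big)\,\iota_{\Delta*}\frac{\psi^m-(-\psi')^m}{\psi+\psi'}.
\end{multline*}
Here $\Delta$ runs over the boundary divisors of the space of covers, with a choice of branch at the node, and $0\le a_\Delta<r$. The integer $e_\Delta$ is the multiplicity of $\Delta$ in the pullback of the boundary of $\Mbar_{h,u+u'}$. The smoothing parameter of the quotient curve vanishes to order at most $r$ times that of the stable curve $C$. So $e_\Delta$ is at most $r$ times the multiplicity of $\Delta$ in the pullback of the boundary of $\overline S$.

The cotangent class at a special point is the $\psi$-class of the quotient, divided by the ramification index. So the second sum in \eqref{eq:K} contributes $\psi$-polynomials of degree $m$. By Grothendieck--Riemann--Roch for $\iota_\delta$, the third sum contributes pushforwards of $\psi$-polynomials of degree $m-1$.

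Each boundary divisor of $\tilde S$ lies over a stratum $S'$, and its quotient curves are those of $S'$. There is one exception, when $\sigma$ has a power exchanging the two branches of the new node. Then the quotient has an extra rational component with three special points, which contributes only a factor $\Mbar_{0,3}$. In every case $c_S$ restricts to $c_{S'}$, and $\alpha$ restricts to a polynomial on $S'$ of no larger height and of bounded norm. Also, $\overline S$ has at most $\nu(S')$ branches along $S'$. Together with \eqref{eq:RH}, this proves the expansion and statements (1), (2) and (4).

For (3), an eigenvalue on the first sum in \eqref{eq:K} has order dividing $\ell r$. An eigenvalue on the second has order dividing a product of two such numbers. The third sum vanishes on $S$. Finally, when $\sigma=\mathrm{id}$, the bundle $\Olog$ differs from the first sum by a permutation bundle, so the same proof applies.
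\end{proof}

\begin{prop}\label{prop:expansion}
For each $k$ there is a constant $A$, and there are polynomials $\Theta_{k,S}$ of height at most $k$ and norm at most $A\nu(S)^A$, such that
\[
[t^k]\,Z_{j,\rho}(t)=\sum_{S\subset\calI_{j,\rho}}(-1)^{\dim S}\sgn(\sigma|J)\,\chi_S\,\langle\Theta_{k,S}\rangle_S.
\]
If $S$ is simple, then $\Theta_{k,S}-\Theta_k$ has height at most $k-1$.
\end{prop}

\begin{proof}
Combine \eqref{eq:lefschetz} and \eqref{eq:csm}. The coefficient of $t^k$ in $\exp\Xi$ is a combination of products of at most $k$ classes $\ch_m(\Omega^\zeta)$. By Lemma \ref{lem:step}(3), the number of products and their coefficients are bounded by a polynomial in the complexity.

Apply Lemma \ref{lem:step} to one factor at a time. A factor accompanied by $t^{i+m}$ raises the height by at most $m+1\le i+m$. We obtain a sum over chains of strata $S_0,\dots,S_l$ with $l\le k$, which we group according to the last stratum $S=S_l$. Such a chain is determined by a list of $l$ orbits of nodes of a curve in $S$. So at most $(k+1)\nu(S)^k$ chains end at $S$. Complexity does not decrease along a chain, and the bounds on height and norm follow.

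Height $k$ is reached only if $l=0$ and every factor has $i=1$ and contributes its $\kappa_m$ term. For simple $S$, such a factor is
\[
\frac{B_{m+1}(1)}{m+1}\cdot\frac{B_{m+1}(2)}{(m+1)!}\,t^{m+1}\kappa_m=m!\,\phi_{m+1}\,t^{m+1}\kappa_m.
\]
These terms add up to $\Theta_k$.
\end{proof}

\section{Graph enumeration in large genus}\label{sec:graphs}

\subsection{The strata which are not simple}

\begin{prop}\label{prop:graphs}
For every $A$,
\[
\sum_{S\text{ not simple}}\nu(S)^A\,\chi_S=O\big(g^{-1/2}\chi_{g,n}\big),
\]
where the sum runs over the strata of all of the stacks $\calI_{j,\rho}$.
\end{prop}

\begin{proof}
By \eqref{eq:HZ} we have $(2\pi)^M\chi_{g,n}\asymp M!$. So we must show that $(2\pi)^M$ times the sum is $O(M!/\sqrt M)$. We write $C$ for constants which depend only on $n$ and $A$, and may change from line to line.

\emph{Step 1: pieces.} A \emph{piece} is an orbit of components of the normalization, with its unlabelled special points and the action of $\sigma$. We use the notation $\ell,r,h,u,u',m$ of \S\ref{subsec:strata}. A piece has at most $3m$ special points, and $u\le m+2$. Call it \emph{plain} if $\ell=r=1$. Fix $m$ and $u$, and let the \emph{mass} of a stack of pieces be $(2\pi)^m$ times the sum of $|\chi^{\mathrm{orb}}|$ over its connected components. We claim that the mass is at most
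\begin{equation}\label{eq:mass}
\frac{C^{u+1}\,m!}{u!}\quad\text{for plain pieces},\qquad\frac{C^m\sqrt{m!}}{u!}\quad\text{for the others}.
\end{equation}
The first bound is \eqref{eq:HZ}, applied to $\chi_{h,u}/u!$ with $2h=m+2-u$.

For the second, $\ell r\ge2$, and by \eqref{eq:RH} there are polynomially many choices of $\ell,r,h,u'$. Each choice contributes at most
\[
(2\pi)^m\,r^{2h+u+u'}\,\frac{\chi_{h,u+u'}}{u!\,u'!},
\]
since a cyclic cover is determined by its monodromy. By \eqref{eq:RH}, we have $r^{2h+u+u'}\le r^{2m/r+4}\le C^m$ and $2h+u\le m/2+2$. Therefore $\chi_{h,u+u'}/u'!\le C^m(2h+u)!\le C^m\sqrt{m!}$, which proves the claim.

\emph{Step 2: gluings.} Take $V$ pieces, with $Q=2E+n$ special points in $B=\sum u_i$ orbits. To build a triple $(C,J,\sigma)$ we make four choices:
\begin{itemize}
\item the markings, in at most $Q^n$ ways;
\item an involution on the remaining orbits, in at most $2^B\sqrt{B!}$ ways;
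\item equivariant identifications of the paired orbits, in at most $2^Q$ ways;
\item the set $J$, in at most $2^Q$ ways.
\end{itemize}
As $B!\le V^B\prod u_i!$, there are at most $C^Q\prod_iV^{u_i/2}\sqrt{u_i!}$ gluings. The sum of the $\chi_S$ is bounded by summing over ordered collections of pieces and their gluings, with the weight $1/V!$.

Fix a small $\varepsilon>0$, to be chosen below. Call a piece \emph{large} if it is plain and $m>\varepsilon M$. Suppose there are $k\le1/\varepsilon$ large pieces, and $V'=V-k$ others of total size $M'$. If $k\le1$, then $\nu\le1+Q+M'$, so $\nu^A\le C\,2^{Q+M'}$. If $k\ge2$, we use $\nu^A\le CM^A$.

The factors $C^Q$ and $2^{M'}$ can be distributed among the pieces and absorbed into \eqref{eq:mass}. Summing over $u$ then leads to the sum $\sum_{u\le m+2}C^{u+1}V^{u/2}/\sqrt{u!}$, which we bound in two ways. By the Cauchy--Schwarz inequality, it is at most $C^V$. Alternatively, put $\lambda=\max(1,V/m)$, so that $\lambda\le\min(V,M/m)$. Then
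\[
\frac{V^{u/2}}{\sqrt{u!}}\le\lambda^{u/2}\sqrt{\frac{m^u}{u!}}\le V\Big(\frac Mm\Big)^{m/2}e^{m/2}.
\]
So there is a constant $C_1$, independent of $\varepsilon$, such that a piece of size $m$ has total weight at most
\[
m!\,C_1^V,\qquad m!\,C_1^mV\Big(\frac Mm\Big)^{m/2},\qquad\sqrt{m!}\;C_1^mV\Big(\frac Mm\Big)^{m/2},
\]
according as it is large, plain but not large, or not plain.

\emph{Step 3: summation.} Sum the product of the factorials of the large pieces over their possible sizes. The result is at most $\theta_k(M-M')!$, where $\theta_0=\theta_1=1$. For $k\ge2$ we may take $\theta_k=M^{k+A}2^{-\varepsilon M}$, which also accounts for the factor $M^A$ above. Moreover $(M-M')!\le M!\,(e/M)^{M'}$. Assign the factor $(e/M)^m$ to each piece of size $m$ which is not large. Its weight becomes at most
\[
V\big(eC_1\sqrt{m/M}\big)^m\quad\text{if it is plain},\qquad V\big(eC_1/\sqrt M\big)^m\quad\text{otherwise}.
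\]
Choose $\varepsilon=(2eC_1)^{-2}$. For large $M$, the sum of these weights over all allowed $m$ is at most $C_2V/\sqrt M$. The total is therefore at most
\[
C\,M!\sum_{k\le1/\varepsilon}\ \sum_{V'}\theta_k\,\frac{C_1^{kV}}{V'!}\Big(\frac{C_2V}{\sqrt M}\Big)^{V'}
\le C_3\,M!\sum_{k\le1/\varepsilon}\ \sum_{V'}\theta_k\Big(\frac{C_3}{\sqrt M}\Big)^{V'},
\]
where we used $V^{V'}/V'!\le e^V$. The pair $(k,V')=(0,0)$ does not occur, and the pair $(1,0)$ describes exactly the simple strata. The remaining terms sum to $O(M!/\sqrt M)$.
\end{proof}

\subsection{The simple strata}

\begin{proof}[Proof of Theorem \ref{thm:A}]
It suffices to treat $f(\xi)=\xi^k$. The sum in the theorem is then $k!\,(2g)^{-k}$ times the coefficient of $t^k$ in \eqref{eq:inclexcl}. Expand this coefficient using Proposition \ref{prop:expansion}. By \eqref{eq:bracket} and Proposition \ref{prop:graphs}, the strata which are not simple contribute $O(g^{k-1/2}\chi_{g,n})$. If $\rho\ne\mathrm{id}$ there are no simple strata, so both limits vanish.

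Let $\rho=\mathrm{id}$. The simple strata with $E$ nodes and $|J|=j$ have dimension $N-E$ and complexity $1+E$. They are covered by $\Mbar_{g-E,n+2E}$, and
\[
\sum\chi_S=\binom Ej\frac{\chi_{g-E,n+2E}}{2^EE!}=\binom Ej\frac{\chi_{g,n}}{2^EE!}\cdot\frac{b_{g-E}}{b_g}.
\]
For fixed $E$, the ratio $b_{g-E}/b_g$ tends to $(2\pi)^{2E}$. It is bounded by $C(2\pi)^{2E}$ for all $E\le g$. By Propositions \ref{prop:theta} and \ref{prop:expansion}, for fixed $E$ we have
\[
k!\,(2g)^{-k}\langle\Theta_{k,S}\rangle_S\longrightarrow\mu_k.
\]
By \eqref{eq:bracket}, this quantity is bounded by a polynomial in $E$, uniformly in $g$. So dominated convergence applies. For $\Mbar_{g,n}$ only $j=0$ occurs, and the limit is
\[
\mu_k\sum_{E\ge0}\frac{(-2\pi^2)^E}{E!}=e^{-2\pi^2}\mu_k.
\]
For $\M_{g,n}$, the term indexed by $E$ is multiplied by $\sum_j(-1)^j\binom Ej$. Only $E=0$ survives, and the limit is $\mu_k$.
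\end{proof}

\section{Level structures}\label{sec:level}

\subsection{Hodge numbers in a tower}

\begin{proof}[Proof of Theorem \ref{thm:B}(1)]
By Looijenga \cite{Loo} and Boggi--Pikaart \cite{BP}, there is a torsion-free normal subgroup $\Gamma_0$ of finite index with the following properties. The space $\overline Y=\Mbar_{\Gamma_0}$ is a smooth projective variety with normal crossings boundary, and it is finite over the stack $\Mbar_{g,n}$. We may assume that $\Gamma_k\subset\Gamma_0$ for all $k$. Put
\[
Y_k=\M_{\Gamma_k},\qquad\overline Y_k=\Mbar_{\Gamma_k},\qquad d_k=[\Gamma_0:\Gamma_k].
\]
The variety $\overline Y_k$ has finite quotient singularities, so its cohomology is pure. Since $\Mod_{g,n}$ is residually finite \cite{Grs}, we have $\bigcap\Gamma_k=1$. The local fundamental group at a boundary point of $\overline Y$ consists of products of Dehn twists about disjoint curves. It is free abelian, and it injects into $\Gamma_0$.

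\emph{Step 1: the boundary is negligible.} Triangulate $\overline Y$ compatibly with its boundary strata, and lift the triangulation to $\overline Y_k$. A simplex in the boundary has $d_k/|T_k|$ preimages, where $T_k$ is the image in $\Gamma_0/\Gamma_k$ of its local fundamental group. As $|T_k|\to\infty$, the total Betti number of $\overline Y_k\smallsetminus Y_k$ is $o(d_k)$. By Lefschetz duality, the restriction $H^*(\overline Y_k)\to H^*(Y_k)$ has kernel and cokernel of dimension $o(d_k)$. It is a morphism of mixed Hodge structures, so
\[
h^{p,q}(\overline Y_k)=\dim\gr^p_FH^{p+q}(Y_k)+o(d_k).
\]

\emph{Step 2: concentration.} The $L^2$-Betti numbers of $\Gamma_0$ vanish outside degree $N$. This follows from Gromov's vanishing theorem \cite{Gro} and the K\"ahler hyperbolicity of moduli space, due to McMullen \cite{McM}; see \cite[Appendix D]{Kid}. The variety $\M_{\Gamma_0}$ is aspherical and has the homotopy type of a finite complex. So L\"uck's approximation theorem \cite{Luc} gives $\dim H^i(Y_k)=o(d_k)$ for $i\ne N$.

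\emph{Step 3: Riemann--Roch.} Blow up boundary strata of $\overline Y$ to obtain a variety $\hat Y$ with simple normal crossings boundary $D=\sum D_i$. Its logarithmic cotangent bundle is the pullback of $\Olog$, and its local fundamental groups still inject into $\Gamma_0$.

Let $\mathcal E_k$ be the pushforward to $\hat Y$ of the structure sheaf of its normalization in $Y_k$. This is Deligne's extension of the local system $\C[\Gamma_0/\Gamma_k]$, whose residues $R_i$ along $D_i$ have eigenvalues in $[0,1)$. Apply Deligne's description of the Hodge filtration \cite{Del} to a toroidal resolution of this normalization. It gives
\[
\sum_i(-1)^i\dim\gr_F^pH^i(Y_k)=(-1)^p\,\chi\big(\hat Y,\Omega^p(\log D)\otimes\mathcal E_k\big).
\]
By \cite[Appendix B]{EV},
\[
\ch(\mathcal E_k)=\sum_\ba\frac{(-1)^{|\ba|}}{\ba!}\,\tr\Big(\prod_iR_i^{a_i}\Big)\prod_iD_i^{a_i},
\]
where the trace is a locally constant function on $\bigcap_{a_i>0}D_i$.

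Each nontrivial element of a local fundamental group has trace zero on $\C[\Gamma_0/\Gamma_k]$ once $k$ is large. By Weyl's criterion, the joint eigenvalues of the residues become equidistributed in the unit cube. Hence
\[
\frac{\ch(\mathcal E_k)}{d_k}\longrightarrow\prod_i\int_0^1e^{-aD_i}\,da=\prod_i\frac{1-e^{-D_i}}{D_i}=\frac{\td(T_{\hat Y}(-\log D))}{\td(T_{\hat Y})}.
\]
The Hirzebruch--Riemann--Roch theorem now shows that
\[
\frac1{[\Mod_{g,n}:\Gamma_k]}\sum_{i,p}(-1)^ie^{tp}\dim\gr_F^pH^i(Y_k)\longrightarrow(-1)^N\int_{\Mbar_{g,n}}\prod_jx_j\,\frac{e^{x_j+t}-1}{e^{x_j}-1}.
\]
Together with Steps 1 and 2, this proves the limit formula. Setting $t=0$ in \eqref{eq:L2} gives $\sum_p\mathsf h^p_{g,n}=\chi_{g,n}$.
\end{proof}

\subsection{The limit in the genus}

\begin{proof}[Proof of Theorem \ref{thm:B}(2)]
As in \eqref{eq:lefschetz}, the right side of \eqref{eq:L2} equals $\int c(\Olog)\exp\Xi$, where $\Xi$ now has only its $\zeta=1$ part, with $\Olog$ in place of $\Omega^1$. Expand it with Lemma \ref{lem:step}, exactly as in Proposition \ref{prop:expansion}. This time all chains start at the open stratum. Hence every other stratum carries a polynomial of height at most $k-1$ in the coefficient of $t^k$.

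By Proposition \ref{prop:graphs} and the count of simple strata in \S\ref{sec:graphs}, we have $\sum_S\nu(S)^A\chi_S=O(\chi_{g,n})$. Using \eqref{eq:bracket} and Proposition \ref{prop:theta}, we conclude that
\[
\frac1{\chi_{g,n}}\sum_p\Big(\frac p{2g}\Big)^k\mathsf h^p_{g,n}=\frac{k!}{(2g)^k}\langle\Theta_k\rangle_{g,n}+O(g^{-1})\longrightarrow\mu_k.
\]
By part (1), the measures $\chi_{g,n}^{-1}\sum_p\mathsf h^p_{g,n}\,\delta_{p/2g}$ are probability measures. Their moments converge to those of the compactly supported measure $\mu$, so they converge weakly to $\mu$. Since $\mu$ has no atoms, the mass of every interval $I$ converges to $\mu(I)$. By part (1) again, this mass is the inner limit in the statement.
\end{proof}

\end{document}
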